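\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\cV{\mathcal{V}}
\newcommand\Af{\mathbb{A}_f}
\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\rO{\mathrm{O}}
\newcommand\SO{\mathrm{SO}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\Mp{\mathrm{Mp}}
\newcommand\IH{\mathit{IH}}
\newcommand\Hdg{\mathrm{Hdg}}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\tr{tr}

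\title{Complete families of polarized K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every degree, a complete subvariety of the moduli space of polarized complex K3 surfaces has dimension at most $12$. The previous general bound was $17$, which is the exact value for quasi-polarized surfaces. Our bound comes from the vanishing of the thirteenth power of the Hodge class away from the nodal divisor. We do not know whether it is optimal.
\end{abstract}

\maketitle

\section{Notation}

We work over $\CC$, and cohomology has complex coefficients unless stated otherwise. Fix $d\geq 1$ and a primitive vector $h$ of square $2d$ in the K3 lattice $\Lambda$. After a change of sign, $h^\perp$ becomes the lattice
$$L=U^{2}\oplus E_8^{2}\oplus\langle 2d\rangle$$
of signature $(19,2)$. Put $V=L\otimes\QQ$, and $Q(x)=\frac12((x_i,x_k))_{i,k}$ for $x\in V^j$. Let $D$ be a component of $\{[z]\in\mathbb{P}(V_\CC):(z,z)=0,\ (z,\bar z)<0\}$, and let $\Gamma$ be the group of isometries of $L$ that preserve $D$ and act trivially on $L^\vee/L$. We consider three varieties:
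\begin{itemize}
\item $\cF=\cF_{2d}=\Gamma\backslash D$ is the moduli space of quasi-polarized K3 surfaces of degree $2d$;
\item $\cM=\cM_{2d}\subset\cF$ is the moduli space of \emph{polarized} K3 surfaces, where $h$ is ample. Its complement, the \emph{nodal divisor}, is the image of the hyperplanes $\delta^\perp$ with $\delta\in L$ and $(\delta,\delta)=2$;
\item $\cF'$ is the $18$-dimensional quotient attached in the same way to $L'=\delta^\perp=U^2\oplus E_8\oplus E_7\oplus\langle 2d\rangle$, for a fixed root $\delta$ of $E_8$.
\end{itemize}
There is a finite morphism $\iota:\cF'\to\cF$ onto a component of the nodal divisor. Objects attached to $L'$ carry a prime.

Let $X$ be an arithmetic quotient of $D$ or $D'$, of dimension $b$. The Hodge class $\lambda$ extends to an ample class on the Baily--Borel compactification $X^*$. The intersection cohomology of $X^*$ is a polarized Hodge structure that satisfies Poincar\'e duality and hard Lefschetz. Since the boundary has dimension one,
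\begin{equation}\label{IH}
H^k(X)=\IH^k(X^*)\ \ (k\leq b-2),\qquad H^k_c(X)=\IH^k(X^*)\ \ (k\geq b+2),
\end{equation}
and for $k\geq 2$ the class $\lambda^k\in H^{2k}(X^*)$ lifts uniquely to $H_c^{2k}(X)$.

\begin{definition}
A class in $H^k(X)$ is \emph{interior} if it comes from $H_c^k(X)$. For $j\leq 6$ we denote by $\Hdg^{2j}\subset H^{2j}(\cF)$ the complex span of the rational classes of type $(j,j)$.
\end{definition}

We also need to vary the level. For $K\subset \rO(V)(\Af)$ compact open, put $X_K=\rO(V)(\QQ)^+\backslash(D\times \rO(V)(\Af)/K)$, where $+$ indicates the stabilizer of $D$. The discriminant kernel gives $X_K=\cF$. For $j\leq 6$ the space $H^{2j}=\varinjlim_K H^{2j}(X_K)$ is a unitary admissible $\rO(V)(\Af)$-module. It splits as $P^{j}\oplus\lambda H^{2j-2}$, where $P^j$ is the primitive part.

If $x\in V^j$ spans a positive definite space of dimension $r$, then $x^\perp\cap D$ defines a special cycle $Z(x)$ of codimension $r$. A symmetric matrix $T\geq0$ of rank $r$ and a function $\varphi\in\cS(V(\Af)^j)$ define a class $Z(T,\varphi)\in H^{2j}$. On the identity component of a neat $X_K$ it equals $(-\lambda)^{j-r}\sum\varphi(x)[Z(x)]$, summed over the orbits of such $x$ with $Q(x)=T$. By Kudla and Millson \cite{KM} (see also \cite{Ku}),
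$$\Phi(\varphi)=\sum_{T\geq0}Z(T,\varphi)\,q^T,\qquad q^T=e^{2\pi i\tr(T\tau)},$$
is a Siegel modular form of genus $j$ and weight $21/2$ with values in $H^{2j}$. The map $\varphi\mapsto\Phi(\varphi)$ is equivariant for the Weil representation of $\rO(V)(\Af)\times\Mp_{2j}(\Af)$.

Let $\cS_L$ be the span of the characteristic functions $\varphi_\mu$ of the cosets $\mu\in(L^\vee/L)^j$. We write $Z(T,\mu)=Z(T,\varphi_\mu)$ and $\Phi=(\Phi(\varphi_\mu))_\mu$. This is a modular form for $\Mp_{2j}(\ZZ)$ whose type is the finite Weil representation $\rho_L$. The corresponding series $\Phi'$ on $\cF'$ has weight $10$ and type $\rho_{L'}$. Spaces of cusp forms are denoted by $S_w(\rho)$.

\section{Complete subvarieties and the Hodge class: a question}

How large can a complete subvariety of a moduli space be? For smooth curves of genus $g$, Diaz \cite{Di} proved the bound $g-2$. For principally polarized complex abelian varieties the answer was found in \cite{GMST}.

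On $\cF$, van der Geer and Katsura \cite{GK} proved that $\lambda^{18}=0$, and Petersen \cite{Pe} extended this vanishing, in cohomology, to all tautological classes of codimension at least $18$. Complete subvarieties of $\cF$ thus have dimension at most $17$. Two general hyperplane sections of $\cF^*$ cut out an example of this dimension. It meets the nodal divisor, however, so it is not a family of polarized surfaces.

Much less is known about $\cM$. Borcherds, Katzarkov, Pantev and Shepherd-Barron \cite{BKPS} showed that $\cM_2$ is affine and that $\cM_{28}$ contains a complete curve. Debarre and Macr\`i \cite{DM} constructed complete curves in $\cM_{2d}$ for all $d\geq 62$. In these degrees the nodal divisor supports no ample divisor, and the Lefschetz hyperplane theorem does not apply to it. To our knowledge, it has remained open whether removing the nodal divisor lowers the bound $17$ in every degree.

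\section{A vanishing theorem on the ample locus}

We prove the following analogue of Diaz's theorem.

\begin{theorem}\label{main}
Let $d\geq 1$.
\begin{enumerate}[\rm(i)]
\item Every complete subvariety of $\cM_{2d}$ has dimension at most $12$.
\item We have $\lambda^{13}=0$ in $H^{26}(\cM_{2d},\QQ)$.
\item Every algebraic cycle of codimension at least $14$ on $\cM_{2d}$ has trivial class in rational cohomology.
\end{enumerate}
\end{theorem}

A complete subvariety of $\cM$ avoids both the nodal divisor and the boundary of $\cF^*$. We treat these two conditions separately.

\begin{theorem}\label{nodal}
For $j\leq 4$ the restriction $\iota^*:\Hdg^{2j}\to H^{2j}(\cF')$ is injective.
\end{theorem}

\begin{theorem}\label{gap}
Every interior class in $\Hdg^{12}$ is the sum of a primitive class and a class in $\lambda^2\,\Hdg^8$.
\end{theorem}

Lefschetz theorems for Shimura varieties, such as that of Venkataramana \cite{Ve}, involve all the Hecke translates of a subvariety. In Theorem \ref{nodal} only one divisor is available. We reduce that theorem to a division property of Siegel cusp forms by theta constants. Theorem \ref{gap} rests on the non-vanishing of a theta lift to a definite orthogonal group. Both proofs start from the Noether--Lefschetz theorem of \cite{BLMM} and, like it, rely on Arthur's classification \cite{Ar}.

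\section{Proof of Theorem \ref{main}}

We prove Theorems \ref{nodal} and \ref{gap} first, and combine them in \S\ref{end}.

\subsection{Noether--Lefschetz cycles}

\begin{lemma}\label{span}
For $1\leq j\leq 6$ the coefficients $Z(T,\mu)$ of $\Phi$ span $\Hdg^{2j}$. Those with $\det T=0$ lie in $\lambda\Hdg^{2j-2}$.
\end{lemma}

\begin{proof}
The second assertion is clear. Since $j<20/3$, the main theorem of \cite{BLMM} (see \cite[Theorem 5(i)]{BL} for this formulation) says that $\Hdg^{2j}$ is spanned by the classes $\lambda^{j-r}[Z(x)]$. Here we may take for $x$ a basis of a primitive positive definite sublattice of $L^\vee$ of rank $r\leq j$. Padding $T$ and $\mu$ with zeros multiplies $Z(T,\mu)$ by a power of $-\lambda$, so it suffices to treat $r=j$.

Put $T=Q(x)$ and $\mu=x\bmod L$. Orthogonal projection identifies $L^\vee$ with $\Lambda/\ZZ h$. Lift $x_i$ to $\beta_i\in\Lambda$ with $0\leq h\cdot\beta_i<2d$. Then $(h,\beta_1,\dots,\beta_j)$ is a basis of a primitive hyperbolic sublattice of $\Lambda$ of rank at most $7$, and its Gram matrix depends only on $(T,\mu)$. By Nikulin \cite{Ni}, such an embedding is unique up to $\rO(\Lambda)$ and its orthogonal complement contains $U$. The latter fact lets us adjust an isometry so that it preserves $D$. Hence the primitive tuples with invariants $(T,\mu)$ form a single $\Gamma$-orbit.

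It follows that $Z(T,\mu)$ is a positive multiple of $[Z(x)]$, plus classes attached to primitive sublattices of smaller determinant. We conclude by induction on the determinant.
\end{proof}

The comparison of the two kinds of cycles for general lattices is studied in \cite{LY}.

\subsection{Division by theta constants}

For $\nu\in(\ZZ/2)^j$ consider the second order theta constant
$$\theta_\nu(\tau)=\sum_{n\in\ZZ^j+\nu/2}e^{2\pi i\,{}^t n\tau n}.$$
These are the theta series of the lattice $\ZZ\delta$. They span a representation $R$ of $\Mp_{2j}(\ZZ)$ of dimension $2^j$. The gluing of $E_7$ and $\ZZ\delta$ inside $E_8$ gives $L'^\vee/L'=L^\vee/L\oplus\ZZ/2$ and $\rho_{L'}=\rho_L\otimes R$. A form $f=(f_{\mu,\nu})$ of weight $10$ and type $\rho_{L'}$ therefore yields a form $\theta\cdot f=(\sum_\nu\theta_\nu f_{\mu,\nu})_\mu$ of weight $21/2$ and type $\rho_L$. On $D'$, the Kudla--Millson Schwartz form of $V$ is that of $V'$ times the Gaussian of $\RR\delta$. This gives the usual pullback formula
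\begin{equation}\label{pull}
\iota^*\Phi=\theta\cdot\Phi'.
\end{equation}

\begin{proposition}\label{division}
In genus $1\leq j\leq 4$, the map $S_{10}(\rho_{L'})\to S_{21/2}(\rho_L)$, $f\mapsto\theta\cdot f$, is surjective.
\end{proposition}

\begin{proof}
Choose a normal subgroup $\Gamma_1\subset\Mp_{2j}(\ZZ)$ of finite index, with neat image in $\Sp_{2j}(\ZZ)$, that acts trivially in $\rho_L$ and in $R$. Let $S$ be a smooth projective toroidal compactification of the corresponding Siegel variety. It has dimension $n=j(j+1)/2$.

The $\theta_\nu$ have no common zero on Siegel space, because twice a principal polarization is base point free. They have none on the Satake boundary either. Indeed, Siegel's operator sends $\theta_{(\nu,0)}$ to $\theta_\nu$, and $\Mp_{2j}(\ZZ)$ preserves $R$ and is transitive on the rational boundary components of each dimension. So $R$ generates a line bundle $N$ on $S$ whose square is the Hodge line bundle. In particular $N$ is nef and big.

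The log canonical bundle of $S$ is $(2j+2)N$, so the cusp forms of weight $w$ for $\Gamma_1$ are the sections of $K_S+(2w-2j-2)N$. Put $k=18-2j$. It suffices to prove that
\begin{equation}\label{mult}
R\otimes H^0(K_S+kN)\longrightarrow H^0(K_S+(k+1)N)
\end{equation}
is surjective: we then tensor with $\rho_L$ and take invariants under the finite group $\Mp_{2j}(\ZZ)/\Gamma_1$.

We use a Koszul argument in the style of Green \cite{Gr}. The complex of sheaves with terms $\wedge^aR\otimes\cO(K_S+(k+1-a)N)$ is exact. By its hypercohomology spectral sequence, \eqref{mult} is surjective provided that, for $1\leq i\leq n$, so is
$$\wedge^{i+2}R\otimes H^i(K_S+(k-i-1)N)\longrightarrow\wedge^{i+1}R\otimes H^i(K_S+(k-i)N).$$
For $i<k$ the target is zero by Kawamata--Viehweg vanishing. We have $n<k$ for $j\leq3$, and $n=k=10$ for $j=4$. This leaves only $j=4$ and $i=10$. In that case the Serre dual map is
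$$\wedge^{11}R^*\longrightarrow\wedge^{12}R^*\otimes H^0(N),\qquad \eta\longmapsto\sum_\nu(\theta_\nu^*\wedge\eta)\otimes\theta_\nu .$$
It is injective, because the $\theta_\nu$ are linearly independent and $11<\dim R=16$.
\end{proof}

\subsection{A local lemma}

Fix a prime $p$. A vector is \emph{spherical} if it is fixed by $\Sp_{2j}(\ZZ_p)$, a group to which we give volume $1$. Let $\omega_s$ be the Weil representation of $\Sp_{2j}(\QQ_p)$ attached to $U^s$. After a partial Fourier transform it is the linear action on $\cS(\QQ_p^{2j})^{\otimes s}$. The characteristic function $\mathbf 1$ of the standard lattice is spherical, and
$$\langle g\mathbf 1,\mathbf 1\rangle=m(g)^{-s},\qquad m(g)=[\ZZ_p^{2j}:\ZZ_p^{2j}\cap g\ZZ_p^{2j}].$$

\begin{lemma}\label{local}
Let $\cV$ be a smooth unitary representation of $\Sp_{2j}(\QQ_p)$ of countable dimension, with a spherical unit vector $u$.
\begin{enumerate}[\rm(i)]
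\item If $s>2j$, then $\int m(g)^{-s}\langle gu,u\rangle\,dg$ converges absolutely and is positive.
\item If $s>j$, then $\cV\otimes\omega_s$ carries a nonzero invariant linear form.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $m^{-s}$ is integrable for $s>2j$. Suppose first that $\cV$ is irreducible. The unramified computation of the doubling integral \cite{Bo,PSR} reads
\begin{equation}\label{unram}
\int m(g)^{-s}\langle gu,u\rangle\,dg=\frac{L(s-j,\cV)}{\zeta_p(s)\prod_{i=1}^j\zeta_p(2s-2i)},
\end{equation}
where $L$ is the standard $L$-factor. For real $s>2j$ the integral is real, depends continuously on $s$, does not vanish by \eqref{unram}, and tends to $1$ as $s\to\infty$. This proves (i).

For $s>j$, the doubling integral divided by $L(s-j,\cV)$ is holomorphic on standard sections \cite[\S11]{GQT}. It defines a linear form on $(\cV\otimes\omega_s)\otimes\overline{(\cV\otimes\omega_s)}$ that is invariant under each of the two copies of the group. By \eqref{unram} this form is nonzero on $(u\otimes\mathbf 1)\otimes\overline{(u\otimes\mathbf 1)}$, which proves (ii).

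In general, write the completion of $\cV$ as a direct integral of irreducible representations. Then (i) follows by integration. Since $\cV$ is smooth of countable dimension, evaluation at almost every fiber is a well-defined equivariant map on $\cV$. It is nonzero on $u$ for a set of fibers of positive measure, and (ii) follows.
\end{proof}

\subsection{Restriction to the nodal divisor}

The next statement is a form of injectivity of the Kudla--Millson lift. We use the doubling method, as Bruinier and Funke \cite{BF} did in genus one. For injectivity in genus two see \cite{KZ}.

\begin{proposition}\label{lift}
For $1\leq j\leq4$, every $f\in S_{10}(\rho_{L'})$ of genus $j$ equals $\ell(\Phi')$ for some linear form $\ell$ on $H^{2j}(\cF')$.
\end{proposition}

\begin{proof}
The product $\Phi'(\tau_1)\cup\Phi'(\tau_2)$ is the restriction to block diagonal matrices of the generating series of genus $2j$. By the Siegel--Weil formula, in the form given in \cite[\S4]{Ku}, the degrees of the coefficients of that series are the coefficients of an Eisenstein series. Thus
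\begin{equation}\label{SW}
\int_{\cF'}\Phi'(\tau_1)\cup\Phi'(\tau_2)\cup\lambda^{18-2j}=c\,E\begin{pmatrix}\tau_1&0\\0&\tau_2\end{pmatrix},\qquad c\neq0,
\end{equation}
where $E$ is the Siegel Eisenstein series of genus $2j$, weight $10$ and type $\rho_{L'}$. Both the theta integral and $E$ converge absolutely, since $V'$ has dimension $20$ and Witt index $2$, and $10>2j+1$.

Let $\cE f$ be the integral of $f(\tau_2)$ against the kernel $E(\mathrm{diag}(\tau_1,-\bar\tau_2))$, for the Petersson measure. By \eqref{SW}, every $\cE f$ has the form $\ell(\Phi')$. It suffices to show that $\cE$ is an automorphism of $S_{10}(\rho_{L'})$.

Write the space of cusp forms of weight $10$ and all levels as an orthogonal sum of irreducible $\Sp_{2j}(\Af)$-modules $\sigma=\otimes_p\sigma_p$. Then
$$S_{10}(\rho_{L'})=\bigoplus_\sigma\bigotimes_p\big(\sigma_p\otimes\overline{\cS}_{L',p}\big)^{\Sp_{2j}(\ZZ_p)}.$$
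Unfolding $E$ (the basic identity of \cite{PSR}) shows that $\cE$ preserves cusp forms and that
$$\langle\cE f,f'\rangle=c'\int_{\Sp_{2j}(\Af)}\langle gf,f'\rangle\,dg,\qquad c'\neq0 .$$
Here $g$ acts diagonally on cusp forms and on the conjugate of the Weil representation. The integral is an orthogonal sum of tensor products of local Hermitian forms $B_p(v,v')=\int\langle gv,v'\rangle\,dg$.

For every $p$, including $p=2$, the lattice $L'\otimes\ZZ_p$ is isomorphic to $\langle-2\rangle\oplus\langle2d\rangle\oplus U^9$. A nonzero vector $v$ of the local space is therefore of the form $u\otimes\mathbf 1$, with $u$ spherical and $\mathbf 1\in\overline{\omega}_9$. As $9>2j$, Lemma \ref{local}(i) gives
$$B_p(v,v)=\int m(g)^{-9}\langle gu,u\rangle\,dg>0 .$$
For $p\nmid 2d$ the local space has dimension at most one, and a unit vector satisfies $|\langle gv,v\rangle|\leq m(g)^{-10}$. Formula \eqref{unram} for the trivial representation then gives $B_p(v,v)=1+O(p^{-2})$. So the product of the $B_p$ is positive definite, and $\cE$ is injective.
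\end{proof}

\begin{proof}[Proof of Theorem \ref{nodal}]
We argue by induction on $j$, the case $j=0$ being trivial. Let $\ell$ be a linear form on $\Hdg^{2j}$ that vanishes on $\lambda\Hdg^{2j-2}$. The singular coefficients of $\ell(\Phi)$ vanish, so it is a cusp form. By Propositions \ref{division} and \ref{lift} and by \eqref{pull}, there is a linear form $\ell'$ on $H^{2j}(\cF')$ with
$$\ell(\Phi)=\theta\cdot\ell'(\Phi')=\ell'(\iota^*\Phi).$$
Lemma \ref{span} gives $\ell=\ell'\circ\iota^*$.

A class in the kernel of $\iota^*$ is thus killed by every such $\ell$, so it equals $\lambda\alpha$ with $\alpha\in\Hdg^{2j-2}$. By \eqref{IH} and hard Lefschetz on $\cF'^*$ we get $\iota^*\alpha=0$. Hence $\alpha=0$ by induction.
\end{proof}

\subsection{Restriction to the boundary}

For $1\leq j\leq 6$ let $\cA_j$ be the unitary $\Mp_{2j}(\Af)$-module of cusp forms of genus $j$, weight $21/2$ and arbitrary level. An irreducible submodule $\sigma$ is the finite part of a cuspidal representation whose real component $\sigma_\infty$ is a holomorphic discrete series. We say that $\sigma$ \emph{has level $L$} if $\bar\sigma\otimes\cS_L$ contains a nonzero vector fixed by $\Sp_{2j}(\widehat\ZZ)$.

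The projection of $\Phi(\varphi)$ to $P^j$ is a cusp form, since its singular coefficients vanish for all $\varphi$. Denote by $[\varphi,f]\in P^j$ its Petersson product with $f\in\cA_j$, and by $P(\sigma)$ the span of the $[\varphi,f]$ with $f\in\sigma$. Let $\Theta_j$ be the sum of the $P(\sigma)$ over all irreducible $\sigma\subset\cA_j$ of level $L$, and put $\Theta_0=\CC$. Only these $\sigma$ occur in the expansion of the primitive part of $\Phi(\varphi_\mu)$. So Lemma \ref{span} gives
\begin{equation}\label{prim}
\Hdg^{2j}\cap P^j\subset\Theta_j .
\end{equation}

By Howe duality \cite{GT}, each $P(\sigma)$ is zero or irreducible, and two nonzero ones are isomorphic exactly when the modules $\sigma$ are. Since $[\varphi,f]$ is antilinear in $f$, every irreducible submodule of $\Theta_j$ is then of the form $P(\sigma)$ with $\sigma$ of level $L$. Let $\chi$ be the discriminant character of $V$.

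\begin{lemma}\label{param}
No two of the modules $\Theta_0,\dots,\Theta_6$ have a common irreducible constituent. If $j=5$ and $P(\sigma)\neq0$, the partial standard $L$-function of $\sigma\times\chi$ is finite and nonzero at $s=7/2$.
\end{lemma}

\begin{proof}
By \eqref{IH} and Zucker's conjecture (proved by Looijenga and by Saper--Stern), a nonzero $P(\sigma)$ occurs in $L^2$-cohomology. Its Satake parameters are therefore those of a discrete automorphic representation of $\SO(V)$ with the infinitesimal character of the trivial representation. The group $\SO(V)$ is split at all finite places. By \cite{Ar,Ta}, these Satake parameters come from an Arthur parameter
$$\psi=\boxplus_i\,\pi_i\boxtimes[a_i],\qquad \sum n_ia_i=20,$$
with infinitesimal character $(\pm\frac12,\dots,\pm\frac{19}2)$. Here $\pi_i$ is a self-dual cuspidal representation of $\mathrm{GL}_{n_i}$, and $[a]$ is the irreducible representation of $\mathrm{SL}_2$ of dimension $a$. A summand with $n_i=1$ has $a_i$ even and contributes $\pm\frac12$. So there is at most one such summand.

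By \cite[Theorem 1.1]{GI}, the Satake parameters of $\sigma$, twisted by $\chi$, come from an Arthur parameter $\psi_\sigma$ of dimension $2j$. The unramified theta correspondence and the uniqueness theorem of \cite{JS} give
$$\psi=\psi_\sigma\boxplus(1\boxtimes[20-2j]).$$
For $\Theta_0$ we have $\psi=1\boxtimes[20]$. In all cases $1\boxtimes[20-2j]$ is the only summand with $n_i=1$, so $\psi$ determines $j$.

Moreover every summand of $\psi_\sigma$ has $n_i\geq2$, hence $a_i\leq j$. For $j=5$ our $L$-value is thus a product of partial $L$-values $L^S(\frac72+t,\pi_i)$ with $|t|\leq2$. These are absolutely convergent Euler products \cite{JS}.
\end{proof}

Let $W=(E_8^2\oplus\langle2d\rangle)\otimes\QQ$, a positive definite space of dimension $17$. For $\phi\in\cS(W(\Af)^5)$ and $y\in W_\CC^5$ with $Q(y)=0$, put
$$\vartheta(\phi,y)=\sum_{x\in W^5}\phi(x)\,\det\big((x_i,y_k)\big)^2\,q^{Q(x)}.$$
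This theta series has a pluriharmonic coefficient and weight $\frac{17}2+2=\frac{21}2$.

\begin{lemma}\label{basis}
If $\sigma\subset\cA_5$ has level $L$ and $P(\sigma)\neq0$, then some $\vartheta(\phi,y)$ is not orthogonal to $\sigma$.
\end{lemma}

\begin{proof}
The Rallis inner product formula \cite[Theorem 1.2]{GQT} applies to the pair $(\Mp_{10},\rO(W))$. It expresses the inner product of two theta lifts of $\sigma_\infty\otimes\sigma$ as the value at $s=3$ of
$$L(s+\tfrac12,\sigma\times\chi)\prod_vZ_v^*(s),$$
where $L$ is the complete $L$-function and the $Z_v^*$ are the normalized local doubling integrals. Local $L$-factors have no zeros, so the first factor does not vanish at $s=3$, by Lemma \ref{param}. The product of the unramified $Z_v^*(3)$ converges and is nonzero.

At a prime $p$, the form $Z_p^*(3)$ is nonzero exactly when the local theta lift of $\sigma_p$ to $\rO(W_p)$ is nonzero \cite[\S11]{GQT}. We have $W_p\cong\langle2d\rangle\oplus U^8$ and $L\otimes\ZZ_p\cong\langle2d\rangle\oplus U^{10}$. Let $\omega$ be the Weil representation attached to $\langle2d\rangle$. Then $\bar\sigma_p\otimes\omega$ is a unitary representation of $\Sp_{10}(\QQ_p)$, and it has a nonzero spherical vector because $\sigma$ has level $L$. By Lemma \ref{local}(ii), the product $\bar\sigma_p\otimes\omega\otimes\omega_8$ has a nonzero invariant linear form. So the local lift is nonzero.

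At the real place, take $y_1,\dots,y_5$ linearly independent with $Q(y)=0$. The Schwartz function $\det((x_i,y_k))^2e^{-2\pi\tr Q(x)}$ is a lowest weight vector of weight $21/2$, so it generates a copy of $\sigma_\infty$. For this function and the lowest weight vector of $\sigma_\infty$, the doubling integral is the integral of the squared modulus of a matrix coefficient of $\sigma_\infty$. It is finite and positive. The real $L$-factor is finite at $7/2$ because $\sigma_\infty$ is tempered.

Some theta lift with these real data is therefore nonzero at a point of $\rO(W)(\mathbb A)$. Translating $\phi$ and $y$ by that point proves the lemma.
\end{proof}

These theta series appear when special cycles are restricted to the boundary. Part (i) of the next lemma is an instance of a phenomenon established in general by Funke and Millson \cite{FM}. We give a direct proof.

Let $(e_1,f_1)$ and $(e_2,f_2)$ be standard bases of the two copies of $U$. For $\varphi\in\cS(V(\Af)^5)$ put
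$$\varphi_W(x)=\int_{\Af^5\times\Af^5}\varphi(x+ae_1+a'e_2)\,da\,da',\qquad x\in W(\Af)^5,$$
where $\widehat\ZZ$ has volume $1$. The map $\varphi\mapsto\varphi_W$ is onto $\cS(W(\Af)^5)$.

\begin{lemma}\label{cycles}
Let $X=\Gamma_K\backslash D$ be the identity component of a neat $X_K$, and let $y\in W_\CC^5$ satisfy $Q(y)=0$. There is a class $\zeta_y\in H_{10}(X)$, orthogonal to $\lambda H^8(X)$, such that:
\begin{enumerate}[\rm(i)]
\item $\langle\Phi(\varphi),\zeta_y\rangle=\vartheta(\varphi_W,y)$ for every $K$-invariant $\varphi$;
\item $\langle\alpha,\zeta_y\rangle=0$ for every $\alpha\in H^{10}(X)$ such that $\lambda\alpha$ is interior.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the points of $D$ as
$$z=f_1+\tau f_2+w-te_2+(t\tau-Q(w))e_1,\qquad w\in W_\CC,$$
with $\im\tau>0$ and $c:=\im t-Q(\im w)/\im\tau>0$. Fix $\tau$ and $c$. The corresponding points form an orbit of the unipotent radical of the stabilizer of the plane $J=\langle e_1,e_2\rangle$. Let $\cN$ be the quotient of this orbit by the intersection of $\Gamma_K$ with the radical. The homotopy class of $\cN\to X$ does not depend on $c$. The section $z$ trivializes the Hodge bundle on $\cN$, so $\lambda$ vanishes there.

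The manifold $\cN$ is a circle bundle over an abelian variety $A$, a quotient of $W_\CC$. Write $w=w_1+\tau w_2$ with $w_1,w_2\in W_\RR$. This identifies $H_1(A)$ with $\CC^2\otimes W_\CC$. The Euler class of $\cN\to A$ is proportional to the alternating form $(w_1,w_2')-(w_2,w_1')$. With $\epsilon_1,\epsilon_2$ the standard basis of $\CC^2$, put
$$\eta_y=\bigwedge_{k=1}^5(\epsilon_1\otimes y_k)\wedge(\epsilon_2\otimes y_k)\in H_{10}(A).$$
Since $Q(y)=0$, the cap product of $\eta_y$ with the Euler class vanishes. So $\eta_y$ lifts to $H_{10}(\cN)$. We let $\zeta_y$ be the image of such a lift in $H_{10}(X)$.

(i) The singular coefficients vanish on both sides, so fix $T>0$. For the positive definite majorant attached to $z$, the vectors $e_1$ and $e_2$ have squared length $O(1/c)$, uniformly in $w$ and $\operatorname{Re}t$. If $Q(x)=T$ and $x\perp z$, then $x_i$ has squared length $2T_{ii}$, so that $(x_i,e_k)=O(c^{-1/2})$. The rational points in the support of $\varphi$ lie in a lattice. For $c$ large, therefore, only tuples $x=\bar x+ae_1+a'e_2$ with $\bar x\in W^5$ contribute to $Z(T,\varphi)$ near $\cN$.

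For such a tuple, the condition $x\perp z$ reads
$$(\bar x_i,w_1)=-a_i,\qquad(\bar x_i,w_2)=-a'_i\qquad(1\leq i\leq5).$$
For fixed $\bar x$, the sum over $(a,a')$ is the pullback of a periodic zero-cycle on $\RR^{10}$ of mean density $\varphi_W(\bar x)$. Its class on $A$ is $\varphi_W(\bar x)\bigwedge_i d(\bar x_i,w_1)\wedge d(\bar x_i,w_2)$. This class takes the value $\varphi_W(\bar x)\det((\bar x_i,y_k))^2$ on $\eta_y$, which proves (i).

(ii) Let $\overline X\to X^*$ be a smooth projective toroidal compactification with simple normal crossing boundary. The boundary divisor $B$ attached to $J$ fibers over a complete modular curve $C$, with fiber $A$ over $\tau$. The class $\lambda|_B$ comes from a class of degree $e>0$ on $C$. Letting $c\to\infty$ shows that $\zeta_y$ and $\eta_y$ have the same image in $H_{10}(\overline X)$.

By neatness, the monodromy of $B\to C$ acts on $\CC^2\otimes W_\CC$ through $\mathrm{SL}_2$, so it fixes $\eta_y$. By Deligne's invariant cycle theorem, the Poincar\'e dual of $\eta_y$ extends to a class in $H^{24}(B)$. Let $\xi\in H^{26}(\overline X)$ be its Gysin image. Then $\xi|_X=0$, and $\lambda\xi$ is the image of $e\zeta_y\in H_{10}(X)=H_c^{28}(X)$.

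The decomposition theorem provides a projection from the direct image of $\CC_{\overline X}$ onto the intersection complex of $X^*$ that is the identity over $X$. On cohomology it commutes with $\lambda$, and with the maps from $H_c^\bullet(X)$ and to $H^\bullet(X)$. So the image $\xi_0\in\IH^{26}(X^*)$ of $\xi$ satisfies $\xi_0|_X=0$ and $\lambda\xi_0=e\zeta_y$. If $\lambda\alpha$ comes from $\kappa\in H_c^{12}(X)$, then by \eqref{IH}
$$e\langle\alpha,\zeta_y\rangle=\langle\alpha,\lambda\xi_0\rangle=\langle\lambda\alpha,\xi_0\rangle=\int_X\kappa\cup\xi_0|_X=0 .$$
This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Let $\gamma\in\Hdg^{12}$ be interior, with Lefschetz decomposition $\gamma=\sum_{j=0}^6\lambda^{6-j}\gamma_j$. Each $\gamma_j$ lies in $\Hdg^{2j}\cap P^j$, hence in $\Theta_j$ by \eqref{prim}. We must show that $\gamma_5=0$.

The interior classes form an $\rO(V)(\Af)$-submodule of $H^{12}$. By Lemma \ref{param}, the semisimple modules $\lambda^{6-j}\Theta_j$ have no common constituents. So $\lambda\gamma_5$ is itself interior.

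If $\gamma_5\neq0$, the module it generates contains a nonzero $P(\sigma)$ with $\sigma$ of level $L$, and all classes in $\lambda P(\sigma)$ are interior. By Lemma \ref{cycles}, for all $\varphi$, all $y$ and all $f\in\sigma$,
$$\langle\vartheta(\varphi_W,y),f\rangle=\langle[\varphi,f],\zeta_y\rangle=0 .$$
This contradicts Lemma \ref{basis}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{end}

For $m\leq6$ let $I^{2m}$ be the image of $H_c^{2m}(\cM)$ in $H^{2m}(\cF)=\IH^{2m}(\cF^*)$. It is a sub-Hodge structure.

\begin{lemma}\label{last}
Every class in $I^{12}\cap\Hdg^{12}$ is primitive, and $I^{2m}\cap\Hdg^{2m}=0$ for $m\leq5$.
\end{lemma}

\begin{proof}
Let $\gamma\in I^{12}\cap\Hdg^{12}$. It comes from a class $\kappa\in H_c^{12}(\cF)$ with $\iota^*\kappa=0$. By Theorem \ref{gap} we have $\gamma=\gamma_6+\lambda^2\beta$, with $\gamma_6$ primitive and $\beta\in\Hdg^8$. Primitivity means that $\lambda^8\gamma_6=0$ in $\IH^{28}(\cF^*)$. Hence
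$$\lambda^8\kappa=\lambda^{10}\beta\quad\text{in }\IH^{28}(\cF^*)=H_c^{28}(\cF).$$
Pulling back by the proper map $\iota$ gives $\lambda^{10}\iota^*\beta=0$ in $H_c^{28}(\cF')=\IH^{28}(\cF'^*)$. As $\cF'$ has dimension $18$, hard Lefschetz yields $\iota^*\beta=0$. So $\beta=0$ by Theorem \ref{nodal}.

If $\gamma\in I^{2m}\cap\Hdg^{2m}$ with $m\leq5$, then $\lambda^{6-m}\gamma$ is both primitive and divisible by $\lambda$. It is therefore zero, and so is $\gamma$.
\end{proof}

Let $m\leq 6$, and let $z\in H^{38-2m}(\cM,\QQ)$ be an algebraic class. The lowest weight part of this group is the image of $\IH^{38-2m}(\cF^*,\QQ)$, so by semisimplicity $z$ lifts to a rational Hodge class $\tilde z$. By Poincar\'e duality on the orbifold $\cM$, we have $z=0$ if $\tilde z$ pairs to zero with $I^{2m}$. Pairing with $\tilde z$ is a morphism of polarizable Hodge structures with Tate target, so it is enough to test it on $I^{2m}\cap\Hdg^{2m}$.

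For $m\leq5$ this space is zero by Lemma \ref{last}, which proves (iii). For $m=6$ its elements are killed by $\lambda^8$, so they pair to zero with $\tilde z=\lambda^{13}$. This proves (ii). Finally $\lambda$ is ample, so $\lambda^k$ has positive degree on any complete subvariety of dimension $k$. Thus (ii) implies (i). \qed

\begin{remark}
We do not determine the exact maximal dimension of a complete subvariety of $\cM_{2d}$. The first obstacle to lowering $12$ by this method is in Proposition \ref{division}, where the inequality $18-2j\geq j(j+1)/2$ fails for $j=5$.
\end{remark}

\section{Another application}

The same bound on the codimension holds for two series of hyper-K\"ahler manifolds, whose moduli spaces have dimension $20$ and $21$.

\begin{corollary}
A complete subvariety of a moduli space of polarized hyper-K\"ahler manifolds has dimension at most $13$ for $K3^{[n]}$-type ($n\geq2$), and at most $14$ for $\mathrm{OG}10$-type.
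\end{corollary}

\begin{proof}
By Eichler's criterion, the orthogonal complement of the polarization is, up to sign, $\widetilde L=U^2\oplus E_8^2\oplus B$. Here $B$ is positive definite, of rank $r=2$ or $3$ respectively. Let $\widetilde X=\widetilde\Gamma\backslash\widetilde D$ be the corresponding quotient. On these manifolds an integral $(1,1)$-class of square $-2$ has a nonzero effective multiple \cite{Ma,MO}, so it is not orthogonal to an ample class. The period map is quasi-finite. A complete subvariety of the moduli space therefore gives a complete $Y\subset\widetilde X$ of the same dimension that avoids all hyperplanes $\delta^\perp$ with $\delta\in\widetilde L$ and $(\delta,\delta)=2$. We may assume that $\dim Y\geq r-1$.

For $v\in B$ primitive of square $2d$, the lattice $L_v=U^2\oplus E_8^2\oplus\ZZ v$ defines a subdomain $D_v\subset\widetilde D$ of codimension $r-1$, and a finite map $\cF_{2d}\to\widetilde X$ with image $S_v$. The closure of $\bigcup D_v$ contains all points whose component in $B\otimes\CC$ is a complex multiple of a real vector. So $\bigcup S_v$ is Zariski dense. We can thus choose a sequence of vectors $v$ such that each proper special subvariety contains only finitely many of the $S_v$.

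The $S_v$ are strongly special, since $L_v^\perp$ is definite. By the equidistribution theorem of Clozel and Ullmo \cite{CU}, the orbits of the groups $\SO(L_v\otimes\RR)^0$ then equidistribute in the arithmetic quotient of $\SO(\widetilde L\otimes\RR)^0$. In particular, the $\widetilde\Gamma$-translates of the $D_v$ are dense among all subdomains of this type. Transversality at a smooth point is an open condition, so some $S_v$ meets $Y$.

The preimage of $Y$ in the corresponding $\cF_{2d}$ is complete, lies in $\cM_{2d}$, and has dimension at least $\dim Y-r+1$. Theorem \ref{main} gives $\dim Y\leq11+r$.
\end{proof}

\end{document}
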